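\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title{On invariable generation by random elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Four random permutations invariably generate the symmetric group with
probability bounded away from zero, and three do not. We show that four is also
the right number for the finite simple groups. Four random elements invariably
generate every such group with probability at least an absolute positive
constant. For three elements the probability tends to zero with increasing rank,
uniformly in the field. For classical groups these statements were known only
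over large fields. For linear groups over a fixed field we also find the
limiting probabilities, in terms of independent Poisson variables.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Jordan showed in 1872 that a proper subgroup of a finite group misses some
conjugacy class. So a group is generated by any choice of one element from each
class, and one may ask how few classes have this property. Elements
$g_1,\ldots,g_m$ of $G$ \emph{invariably generate} $G$ if no proper subgroup
contains a conjugate of each $g_i$. Write $P_m(G)$ for the chance that $m$
independent uniform elements do so. This is the chance that $m$ Frobenius
classes suffice to identify a Galois group.

The study of $P_m(S_n)$ goes back to Dixon \cite{Dx}. \L uczak and Pyber
\cite{LP} showed that it stays away from zero for some fixed $m$. Pemantle,
Peres and Rivin \cite{PPR} proved that $m=4$ works, and Eberhard, Ford and Green
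\cite{EFG} proved that $P_3(S_n)\to0$.

For groups of Lie type of bounded rank, Garzoni and McKemmie \cite{GM} showed
that two elements are enough. For classical groups of growing rank over $\F_q$,
McKemmie \cite{Mc} proved that four are enough when $q$ is sufficiently large,
and that $P_3\to0$ when both $q$ and the rank tend to infinity. Her argument
uses the fact that most elements have distinct eigenvalues when $q$ is large. It
leaves open the case of small fields, for instance $SL_n(2)$. There some bounded
number of elements is known to work (Anzanello, Lucchini and Tracey \cite{ALT}),
but to our knowledge the correct number has not been determined. We determine
it.

\begin{theorem}\label{four}
There is an absolute constant $c>0$ such that $P_4(G)\ge c$ for every nonabelian
finite simple group $G$.
\end{theorem}

Define the rank of $A_n$ to be $n$, the rank of a group of Lie type to be its
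untwisted Lie rank, and the rank of a sporadic group to be $0$.

\begin{theorem}\label{three}
For a sequence $G_i$ of nonabelian finite simple groups the following are
equivalent:
\begin{enumerate}
\item $P_3(G_i)\to0$,
\item $P_2(G_i)\to0$,
\item the rank of $G_i$ tends to infinity.
\end{enumerate}
\end{theorem}

The approach comes from the work of Diaconis, Fulman and Guralnick \cite{DFG} on
fixed points. They show that among the primitive actions of $S_n$ only those on
$k$-sets matter. In those actions a fixed point is a union of cycles, so the
number $F_k$ of fixed points has mean one and converges to a polynomial in
independent Poisson variables. We use a weighted form of the identity $E(F_k)=1$,
and we carry the description by unions of cycles over to subspaces.

Section \ref{tori} attaches a uniform permutation to a uniform element of a
classical group, exactly and for every $q$. Only the short cycles can fail to
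describe the invariant subspaces. Section \ref{known} states the theorems that
we quote. Section \ref{sets} estimates the chance that four permutations fix
sets of a common size, uniformly under the condition that they have no short
cycles. Theorems \ref{four} and \ref{three} are proved in Sections \ref{secfour}
and \ref{secthree}. Section \ref{linear} computes
$\lim_n P_m(PSL_n(q))$, and Section \ref{related} gives applications.

It is worth seeing why the obvious bound is not enough. For a maximal subgroup
$M$, let $i(M)$ be the proportion of elements with a fixed point on $G/M$.
Straight from the definition,
\begin{equation}\label{union}
\max_M\, i(M)^m\le 1-P_m(G)\le\sum_M i(M)^m ,
\end{equation}
where $M$ runs over representatives of the conjugacy classes. For the stabilizer
of a $k$-set or a $k$-space, $i(M)$ is about $k^{-0.086}$ (see Theorem
\ref{subspace}). So the sum in \eqref{union} is unbounded for $m\le11$.

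Throughout, $C$ denotes an absolute constant that may change from line to line.
No estimate depends on $q$ unless we say so.

\section{Tori and cycles}\label{tori}

Let $X$ be one of
\[
SL_n(q),\quad SU_n(q),\quad Sp_{2n}(q),\quad \Omega_{2n+1}(q)\ (q\text{ odd}),
\quad \Omega^{\pm}_{2n}(q),
\]
with $n$ large, and let $V$ be the natural module. A subgroup of $X$ mapping
onto the simple group $X/Z(X)$ is all of $X$. Hence $P_m(X)=P_m(X/Z(X))$.

Let $\tilde X$ be the group of rational points of the corresponding connected
group $GL$, $GU$, $Sp$ or $SO$. (For orthogonal groups with $q$ even,
$\tilde X=X$.) Then $X$ is normal in $\tilde X$, has index at most $q+1$, and
contains every unipotent element.

Each Frobenius-stable maximal torus has a \emph{type}, which is a twisted
conjugacy class in the Weyl group. We represent the type by an element $w$ of
the following set $W$, and write $T_w\le\tilde X$ for the rational points of the
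torus.
\begin{itemize}
\item In the linear and unitary cases, $W=S_n$.
\item For $Sp_{2n}$ and $\Omega_{2n+1}$, $W$ is the group of signed permutations
of $n$ letters.
\item For $\Omega^\epsilon_{2n}$, $W$ is the set of signed permutations of total
sign $\epsilon$.
\end{itemize}
The sign of a cycle is the product of the signs along it, and the total sign is
the product of all the signs. In every case a uniform $w\in W$ has a uniform
underlying permutation $\pi\in S_n$.

The next proposition is a known consequence of Steinberg's counting theorems. It
is the basis of the method of Lehrer \cite{Le} and of Niemeyer and Praeger
\cite{NP}. We include the proof because we need it as an exact coupling.

\begin{prop}\label{coupling}
There are random variables $(g,w,t)$ such that $g$ is uniform in $X$, $w$ is
uniform in $W$, $t$ is uniform in $T_w\cap X$ given $w$, and the semisimple part
of $g$ is conjugate to $t$ in $\tilde X$. Moreover
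$[T_w:T_w\cap X]=[\tilde X:X]$ for all $w$.
\end{prop}

\begin{proof}
Consider pairs $(T,s)$, where $T$ is a stable maximal torus and $s$ is a
rational point of $T$. Fix a semisimple $s\in\tilde X$, and let $H$ be its
connected centralizer. The tori $T$ containing $s$ are the stable maximal tori
of $H$. The elements of $\tilde X$ with semisimple part $s$ are the $su$ with $u$
a rational unipotent element of $H$. By Steinberg \cite[14.14, 15.1]{St}, both
sets have size $|H(\F_q)|_p^2$, where $p$ is the characteristic. So there is a
bijection from $\tilde X$ to the set of pairs which sends $g$ to a pair whose
second entry is the semisimple part of $g$.

There are $|\tilde X|/(|T_w|z_w)$ tori of type $w$, where $1/z_w$ is the
proportion of $W$ in the class of $w$ \cite[\S3.3]{Ca}. Each lies in $|T_w|$
pairs. So a uniform pair has type $w$ with probability $1/z_w$, and its second
entry is uniform in the torus.

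Finally, $g\in X$ if and only if $s\in X$. Given the torus, this has probability
at least $1/[\tilde X:X]$, and overall it has exactly that probability. So
equality holds for each torus. Now condition on $g\in X$.
\end{proof}

{\it Remarks and examples:} The structure of $T_w$ is standard; see \cite{BG}
or \cite{NP}. We have $T_w=\prod_\gamma T_\gamma$ and $V=\bigoplus_\gamma
V_\gamma$, with $\gamma$ running over the cycles of $w$. For $\Omega_{2n+1}$
there is one more summand, a line $V_0$ on which $T_w$ is trivial. If $V$ has a
form, the summands are nondegenerate and mutually orthogonal. Let $\gamma$ have
length $\ell$, and write $t=(t_\gamma)$. In the lists of eigenvalues below,
$0\le i<\ell$.

\begin{enumerate}
\item In the linear case $\dim V_\gamma=\ell$ and
$T_\gamma=\F_{q^\ell}^{\times}$. The eigenvalues on $V_\gamma$ are the
$t_\gamma^{q^i}$. If they are distinct, $V_\gamma$ is irreducible under $t$.

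\item In the unitary case $\dim V_\gamma=\ell$, and $T_\gamma$ is cyclic of
order $q^\ell-(-1)^\ell$. The eigenvalues are the $t_\gamma^{(-q)^i}$. If they
are distinct, then $V_\gamma$ is irreducible for $\ell$ odd. For $\ell$ even it
is the sum of two totally isotropic irreducible subspaces of dimension $\ell/2$.

\item In the remaining cases $\dim V_\gamma=2\ell$, and $T_\gamma$ is cyclic of
order $q^\ell-\epsilon$, where $\epsilon$ is the sign of $\gamma$. The
eigenvalues are the $t_\gamma^{\pm q^i}$. If they are distinct, then $V_\gamma$
is irreducible for $\epsilon=-1$. For $\epsilon=1$ it is the sum of two totally
isotropic irreducible subspaces of dimension $\ell$. In the orthogonal cases
$V_\gamma$ has type $\epsilon$.
\end{enumerate}

Call $\gamma$ \emph{regular} if the eigenvalues of $t$ on $V_\gamma$ are
distinct and none of them occurs on another summand. Over a small field, short
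cycles are often irregular. Long cycles are not.

\begin{lemma}\label{regular}
For $K\ge2$, the chance that some cycle of length at least $K$ is irregular is
at most $C2^{-K/2}$.
\end{lemma}

\begin{proof}
First let $t$ be uniform in all of $T_w$. Then the $t_\gamma$ are independent,
and $|T_\gamma|\ge q^\ell/2$.

If an eigenvalue is repeated on $V_\gamma$, then $t_\gamma^2=1$ or
$t_\gamma^{q^j}=t_\gamma^{\pm1}$ for some $1\le j\le\ell/2$. There are at most
$6q^{\ell/2}$ such elements, so the chance is at most $12q^{-\ell/2}$. This also
covers an eigenvalue shared with $V_0$. The mean number of $\ell$-cycles is at
most $1/\ell$.

Suppose that cycles $\gamma\ne\gamma'$ of lengths $\ell\ge\ell'$ share an
eigenvalue. Then they have the same set of eigenvalues, so $t_\gamma$ is one of
at most $2\ell'$ elements determined by $t_{\gamma'}$. The chance is at most
$4\ell'q^{-\ell}$. The mean number of such pairs of cycles is at most
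$1/(\ell\ell')$.

Summing over $\ell\ge K$ and $\ell'\le\ell$ gives $Cq^{-K/2}$. Conditioning on
$t\in X$ multiplies this by at most $q+1$, and
$(q+1)q^{-K/2}\le3\cdot2^{-K/2}$.
\end{proof}

\section{Some known theorems}\label{known}

The first two results say that only fixed sets and fixed subspaces matter, with
one exception in characteristic $2$.

\begin{theorem}[\cite{LP}]\label{thLP}
The proportion of elements of $S_n$ lying in a transitive subgroup other than
$A_n$ and $S_n$ tends to $0$.
\end{theorem}

Let $I(X)$ be the union of the maximal subgroups of $X$ that are irreducible on
$V$. When $X=Sp_{2n}(q)$ with $q$ even, omit the subgroups $O^\pm_{2n}(q)$.

\begin{theorem}[Fulman and Guralnick \cite{FG}; see {\cite[Theorem 8.3]{DFG}}]
\label{thFG}
As $n\to\infty$, $|I(X)|/|X|\to0$ uniformly in $q$.
\end{theorem}

\begin{theorem}[{\cite[Section 3]{EFG}}]\label{thEFG}
For every $\varepsilon>0$ there is an $L$ with the following property. For all
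large $n$, with probability at least $1-\varepsilon$ there is a $k$ with
$1\le k\le L$ such that three independent uniform elements of $S_n$ each fix a
$k$-set.
\end{theorem}

\begin{theorem}[\cite{GM}, \cite{KLS}]\label{thGM}
For each $r$, $P_2(G)$ is bounded away from zero on the nonabelian finite simple
groups of rank at most $r$.
\end{theorem}

Here \cite{GM} treats groups of Lie type. The finitely many other groups are
covered by \cite{KLS}, where every finite simple group is shown to have an
invariably generating pair.

Let $A_j(\pi)$ be the number of $j$-cycles of $\pi$. We also use Goncharov's
theorem that, for fixed $L$, the variables $A_1,\ldots,A_L$ converge to
independent Poisson variables with means $1,1/2,\ldots,1/L$ (see \cite[Theorem
4.1]{DFG}).

\section{Common fixed sets of four permutations}\label{sets}

Let $F_k(\pi)$ be the number of $k$-sets fixed by $\pi$. For weights
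$\theta_1,\theta_2,\ldots$ let $h_n$ be the mean of $\prod_j\theta_j^{A_j}$ on
$S_n$. The cycle index gives
\begin{equation}\label{index}
\sum_{n\ge0}h_nx^n=\exp\Big(\sum_{j\ge1}\frac{\theta_jx^j}{j}\Big).
\end{equation}

\begin{lemma}\label{weights}
Suppose that $0\le\theta_j\le\theta$ for all $j$. Then
\[
E\Big(F_k\prod_j\theta_j^{A_j}\Big)=h_kh_{n-k}
\qquad\text{and}\qquad
h_n\le\frac{\theta}{n}\exp\Big(\sum_{j\le n}\frac{\theta_j}{j}\Big).
\]
\end{lemma}

\begin{proof}
Each $k$-set is fixed with probability $1/\binom nk$. Given that it is fixed,
the restrictions of $\pi$ to the set and to its complement are independent and
uniform. This proves the identity. Differentiating \eqref{index} gives
$nh_n=\sum_{j=1}^n\theta_jh_{n-j}\le\theta\sum_{i<n}h_i$. To bound the last sum,
delete the terms with $j>n$ from the exponent in \eqref{index} and put $x=1$.
\end{proof}

Let $R_K$ be the event that $\pi$ has no cycle shorter than $K$. By Goncharov's
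theorem, $P(R_K)\to\exp(-\sum_{j<K}1/j)\ge1/(eK)$. So
\begin{equation}\label{rough}
P(R_K)\ge\frac1{3K}\qquad\text{for }n\ge n_0(K).
\end{equation}

The next proof uses the truncated first moment method of \cite{PPR} and
\cite{EFG}. The point for us is that the constants do not depend on $K$.

\begin{prop}\label{common}
There is an absolute $\beta>0$ with the following property. Let $J\ge K\ge1$,
$D\ge0$ and $n\ge n_0(K)$. Let $\pi_1,\ldots,\pi_4$ be independent uniform
permutations conditioned on $R_K$. The chance that, for some $k$ with
$J+D\le k\le n/2$, each $\pi_i$ fixes a set with size in $[k-D,k]$ is at most
$C(D+1)^4J^{-\beta}$.
\end{prop}

\begin{proof}
Let $N_k=A_1+\cdots+A_k$, and put $z=1.04$. For $K\le k\le n$, take $\theta_j$
equal to $0$, $z$ and $1$ on the ranges $j<K$, $K\le j\le k$ and $j>k$. We use
$\sum_{K\le j\le k}1/j\le1+\log(k/K)$ and $\sum_{k<j\le n}1/j\le\log(n/k)$.
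Lemma \ref{weights} and \eqref{rough} give
\[
E(z^{N_k}\mid R_K)\le3K\cdot\frac zn\cdot e^z\Big(\frac kK\Big)^z\cdot\frac nk
\le9k^{z-1}.
\]
By Markov's inequality, $P(N_k>z\log k\mid R_K)\le9k^{-\beta}$, where
$\beta=z\log z-z+1$. Note that $0<\beta<0.08$.

Call $\pi$ \emph{typical} if $N_k\le1.05\log k$ whenever $J\le k\le n/2$. Apply
the last bound at the powers of $2$ in $[J,n]$. Each relevant $k$ has such a
power in $[k,2k)$, and $1.04\log(2k)\le1.05\log k$ once $k$ exceeds an absolute
constant. Hence
\begin{equation}\label{atypical}
P(\pi\text{ is not typical}\mid R_K)\le CJ^{-\beta}.
\end{equation}

Now let $J\le k\le n/2$, and take $\theta_j$ equal to $0$, $1/2$ and $1$ on the
same three ranges. Lemma \ref{weights} bounds both $h_k$ and $h_{n-k}$ by
$k^{-1}(ek/K)^{1/2}$. So
\[
E(F_k2^{-N_k}\mid R_K)\le3K\cdot\frac1{k^2}\cdot\frac{ek}{K}\le\frac9k .
\]
The powers of $K$ have cancelled. Since $1.05\log2<0.73$, we get
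\[
P(F_k>0\text{ and $\pi$ is typical}\mid R_K)\le9k^{-0.27}.
\]
The chance that all four permutations are typical and the stated event occurs is
therefore at most
\[
\sum_{k\ge J+D}\big(9(D+1)(k-D)^{-0.27}\big)^4\le C(D+1)^4J^{-0.08}.
\]
Adding four times \eqref{atypical} finishes the proof.
\end{proof}

Say that $\pi_1,\ldots,\pi_4$ have a \emph{common size} if they all fix a
$k$-set for some $0<k<n$. Taking complements, we may assume $k\le n/2$. On $R_K$
we must have $k\ge K$. So the case $J=K$, $D=0$ gives the following.

\begin{cor}\label{nocommon}
For $n\ge n_0(K)$, four independent uniform permutations conditioned on $R_K$
have a common size with probability at most $CK^{-\beta}$.
\end{cor}

\section{Four elements}\label{secfour}

We begin with a criterion for invariable generation. Let $(g_i,w_i,t_i)$,
$1\le i\le4$, be triples as in Proposition \ref{coupling}, with underlying
permutations $\pi_i$.

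\begin{prop}\label{criterion}
The elements $g_1,\ldots,g_4$ invariably generate $X$ if all of the following
hold.
\begin{enumerate}
\item[(a)] The $\pi_i$ have no common size.
\item[(b)] Every cycle of every $w_i$ is regular.
\item[(c)] $g_1\notin I(X)$.
\item[(d)] In the unitary case, $w_1$ has a cycle of odd length. In the
symplectic and orthogonal cases, $w_1$ has a negative cycle.
\item[(e)] For $Sp_{2n}$ and $\Omega_{2n+1}$, $w_1$ and $w_2$ have different
total signs.
\end{enumerate}
\end{prop}

\begin{proof}
By (b), $t_i$ has distinct eigenvalues. So $g_i$ is semisimple and conjugate to
$t_i$, and each $t_i$-invariant subspace is a sum of some of the irreducible
pieces listed in Section \ref{tori}. Suppose that a maximal subgroup $M$
contains a conjugate of each $g_i$.

Assume first that $M$ is reducible, and let $U$ be a minimal nonzero invariant
subspace. In the linear case, $\dim U$ is a sum of cycle lengths of each
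$\pi_i$, contrary to (a). In the other cases each $t_i$ preserves an isometric
copy of $U$. Since $U\cap U^\perp$ is invariant, $U$ is either nondegenerate or
totally isotropic for the bilinear or hermitian form.

If $U$ is totally isotropic, its copy contains no nondegenerate piece, and at
most one of the two pieces of any other $V_\gamma$. Put $k=2\dim U$ in the
unitary case and $k=\dim U$ otherwise. Then $k$ is a sum of lengths of even
cycles, respectively of positive cycles, of each $w_i$. By (d), $k<n$. This
contradicts (a).

If $U$ is nondegenerate, its copy is a sum of whole spaces $V_\gamma$, together
with $V_0$ when $X=\Omega_{2n+1}(q)$ and $\dim U$ is odd. The total length $k$
of the cycles used depends only on $\dim U$. By (a), $k=0$ or $k=n$. As $U$ is
proper and nonzero, $X=\Omega_{2n+1}(q)$ and the copy is $V_0$ or $V_0^\perp$.
The type of $V_0^\perp$ is the total sign of $w_i$. So all the total signs
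agree, contrary to (e).

Thus $M$ is irreducible. By (c), $X=Sp_{2n}(q)$ with $q$ even and
$M=O^\epsilon_{2n}(q)$. The conjugate of $g_i$ in $M$ has odd order. So it is a
semisimple element of $\Omega^\epsilon_{2n}(q)$, and lies in a torus of that
group whose type $w_i'$ has total sign $\epsilon$. Because the eigenvalues are
distinct, the number of negative cycles of either $w_i$ or $w_i'$ equals the
number of self-reciprocal irreducible factors of the characteristic polynomial.
Hence every $w_i$ has total sign $\epsilon$, again contrary to (e).
\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
By Theorem \ref{thGM} and the classification of finite simple groups, it is
enough to treat $A_n$ and the groups $X$ for $n$ larger than an absolute
constant.

Take four independent triples for $X$, and condition on $R_K$ for each $\pi_i$.
By \eqref{rough}, this event has probability at least $(3K)^{-4}$. For an event
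involving only one triple, the conditioning multiplies the probability by at
most $3K$. We check the conditions of Proposition \ref{criterion}.

Condition (a) fails with probability at most $CK^{-\beta}$, by Corollary
\ref{nocommon}. All cycles now have length at least $K$, so (b) fails with
probability at most $CK2^{-K/2}$, by Lemma \ref{regular}. Fix an absolute $K$
for which these two bounds add up to less than $1/8$.

Before conditioning, (c) fails with probability $o(1)$ as $n\to\infty$, by
Theorem \ref{thFG}. The same is true of (d). Indeed, Lemma \ref{weights} with
$\theta_j$ the indicator of even $j$ shows that all cycles are even with
probability $O(n^{-1/2})$. Given $\pi$, all cycles are positive with probability
at most $2^{1-N_n}$, and Lemma \ref{weights} with $\theta_j=1/2$ shows that this
has mean $O(n^{-1/2})$. So for large $n$, the conditional chance that (c) or (d)
fails is less than $1/8$.

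Where (e) applies, the total signs are uniform and independent of the $\pi_i$,
so it holds with probability $1/2$. Altogether $P_4(X)\ge\frac14(3K)^{-4}$ for
all large $n$ and all $q$.

For $A_n$ the argument is that of \cite{PPR}, with attention to parity. By
\eqref{index}, the mean of $\operatorname{sgn}(\pi)1_{R_K}$ is the coefficient
of $x^n$ in the entire function $(1+x)\exp(\sum_{j<K}(-x)^j/j)$. It tends to
$0$, so $P(\pi\text{ is even}\mid R_K)\to1/2$. Hence four even permutations
conditioned on $R_K$ have a common size with probability at most $CK^{-\beta}$
for large $n$. Fix $K$ so that this is less than $1/2$. Without a common size,
no intransitive subgroup contains conjugates of all four. Theorem \ref{thLP}
disposes of the proper transitive subgroups.
\end{proof}

\section{Three elements}\label{secthree}

Theorem \ref{thEFG} may produce its common size from very short cycles, and
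these need not be regular. We first move the common size to long cycles.

\begin{lemma}\label{window}
Given $K$ and $\varepsilon>0$, there is a $K'>K$ with the following property.
For all large $n$, with probability greater than $1-\varepsilon$ there is a $k$
with $0<k<K'$ such that each of three independent uniform permutations has a set
of cycles, with lengths in $[K,K')$, of total length $k$.
\end{lemma}

\begin{proof}
Take three independent random multisets of positive integers, in each of which
the multiplicities of $j=1,2,\ldots$ are independent Poisson variables with
means $1/j$. By Theorem \ref{thEFG} and Goncharov's theorem, they almost surely
have a common positive finite subsum.

This remains true given that none of them has an element less than $K$, since
that event has positive probability. The conditioning does not change the law of
the elements that are at least $K$. So almost surely there is a common positive
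subsum using only such elements. With probability greater than $1-\varepsilon$
it is less than some fixed $K'$. Now apply Goncharov's theorem again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
Since $P_2\le P_3$, (1) implies (2). Theorem \ref{thGM} shows that (2) implies
(3). Assume (3). For $A_n$, (1) follows from Theorem \ref{thEFG}: conditioning
on three even permutations multiplies probabilities by at most $8$, and $A_n$ is
transitive on $k$-sets.

Now take three independent triples $(g_i,w_i,t_i)$ for $X$. Given
$\varepsilon>0$, use Lemma \ref{regular} to choose $K_0$ so that, with
probability at least $1-\varepsilon$, all cycles of length at least $K_0$ in all
three triples are regular. Apply Lemma \ref{window} four times to get
$K_0<K_1<\cdots<K_4$. For large $n$, with probability at least $1-5\varepsilon$,
the regularity holds and each interval $[K_{a-1},K_a)$ supplies three sets of
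cycles, one from each $w_i$, with a common total length less than $K_a$.

In the signed cases, attach to each interval the vector in $\{\pm1\}^3$ whose
$i$th entry is the product of the signs of the chosen cycles of $w_i$. Any four
vectors in this group have a nonempty subfamily with product $(1,1,1)$. Take the
unions of the corresponding sets of cycles. In the unsigned cases just use the
first interval. Either way we obtain sets $\Gamma_i$ of regular cycles of $w_i$
with a common total length $k$, where $0<k<4K_4$. In the signed cases the signs
in each $\Gamma_i$ have product $1$.

Put $U_i=\bigoplus_{\gamma\in\Gamma_i}V_\gamma$. By regularity, $U_i$ is a sum
of primary components of $t_i$, so it is preserved by everything that commutes
with $t_i$. As $g_i$ commutes with its semisimple part, $g_i$ preserves an
$\tilde X$-translate of $U_i$. The three subspaces have the same dimension. They
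are nondegenerate if there is a form, and of plus type if the form is quadratic.

For large $n$, $X$ is transitive on such subspaces. This is clear in the linear
case. Otherwise it follows from Witt's lemma, because the isometry group of
$U_i^\perp$ meets every coset of $X$ in the isometry group of $V$. So the
stabilizer of $U_1$ contains an $X$-conjugate of each $g_i$. Hence
$P_3(X)\le5\varepsilon$ for all large $n$ and all $q$.
\end{proof}

\section{Limits for linear groups}\label{linear}

Fix $q$. For each monic irreducible $\phi\ne x$ in $\F_q[x]$ and each $j\ge1$,
take independent Poisson variables $Y_{\phi,j}$ with means
\[
E(Y_{\phi,j})=\frac1{j\,(q^{j\deg\phi}-1)},
\qquad\text{and put}\qquad M_\phi=\sum_{j\ge1}jY_{\phi,j}.
\]
Let $\cL$ be the set of finite sums $\sum_\phi a_\phi\deg\phi$ with integers
$0\le a_\phi\le M_\phi$. For independent copies $\cL_1,\ldots,\cL_m$ of $\cL$,
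define
\[
p_m(q)=P\big(\cL_1\cap\cdots\cap\cL_m=\{0\}\big).
\]

\begin{theorem}\label{limit}
For fixed $q$ and $m\ge1$, $P_m(PSL_n(q))\to p_m(q)$ as $n\to\infty$. The limit
is $0$ for $m\le3$ and is at least $c$ for $m\ge4$.
\end{theorem}

\begin{proof}
A matrix fixes a $k$-space if and only if its characteristic polynomial has a
divisor of degree $k$. Let $B$ be the event that the $m$ characteristic
polynomials have divisors of a common degree $k$ with $0<k<n$. Let $B_J$ be the
same event with $0<k\le J$. By Theorem \ref{thFG},
$1-P_m(SL_n(q))=P(B)+o(1)$.

We first find the limit of $P(B_J)$. (The law of the small factors goes back to
Stong \cite{Sto} for $GL_n(q)$.) Let $L>J$. By Lemma \ref{regular}, outside an
event of probability $C2^{-L/2}$, the irreducible factors of degree at most $J$
all come from cycles of length at most $L$. With probability tending to $1$
there is also a longer cycle. The norm map of that cycle is onto, so under the
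condition $\det t=1$ the coordinates $t_\gamma$ of the other cycles are still
independent and uniform.

Let $\deg\phi=d$. A cycle of length $jd$ contributes $\phi^j$ exactly when
$t_\gamma$ is a root of $\phi$, and this has probability $d/(q^{jd}-1)$. By
Goncharov's theorem and Poisson thinning, the numbers of such cycles converge
jointly to the $Y_{\phi,j}$. Letting $L\to\infty$, we see that the
multiplicities of the $\phi$ of degree at most $J$ converge jointly to the
$M_\phi$. Therefore
\[
\lim_{J\to\infty}\lim_{n\to\infty}P(B_J)=1-p_m(q).
\]

It remains to show that $\limsup_nP(B\setminus B_J)\to0$ as $J\to\infty$. For
$m\le3$ this follows from Section \ref{secthree}, which shows that $P(B_J)$
itself is close to $1$.

Let $m\ge4$ and $\varepsilon>0$. By Lemma \ref{regular}, with probability at
least $1-\varepsilon$ all irregular cycles of the first four triples are shorter
than some fixed $L$. The cycles of a permutation that are shorter than $L$ have
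mean total length at most $L$. So there is a $D$, independent of $n$, such that
with probability at least $1-2\varepsilon$ the irregular cycles of each of these
triples have total length at most $D$. Regular cycles give irreducible factors.
Thus a divisor of degree $k$ forces $\pi_i$ to fix a set with size in $[k-D,k]$.
On $B\setminus B_J$ there is a common degree in $(J,n/2]$. Proposition
\ref{common} with $K=1$ gives, for $J>D$ and large $n$,
\[
P(B\setminus B_J)\le2\varepsilon+C(D+1)^4(J-D)^{-\beta}.
\]
This proves the convergence. The last sentence follows from Theorems \ref{four}
and \ref{three}.
\end{proof}

{\it Examples.} Summing the Poisson means gives
$P(M_\phi=0)=\prod_{i\ge1}(1-q^{-i\deg\phi})$.

$k=1$: We have $P(1\notin\cL)=\prod_{i\ge1}(1-q^{-i})^{q-1}$. This is about
$.2888$ for $q=2$, and it tends to $1/e$ as $q\to\infty$.

$k=2$: For $q=2$, $2\notin\cL$ means that $M_{x+1}\le1$ and $M_{x^2+x+1}=0$. So
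\[
P(2\notin\cL)=2\prod_{i\ge1}(1-2^{-i})(1-4^{-i})\doteq.3977 .
\]

The coupling also gives the order of the terms in \eqref{union}. Put
\[
f(k)=k^{-\delta}(1+\log k)^{-3/2},\qquad
\delta=1-\frac{1+\log\log2}{\log2}\doteq.086 .
\]
Let $i(n,k)$ be the proportion of elements of $S_n$ that fix a $k$-set.
Eberhard, Ford and Green \cite{EFG2} proved that $i(n,k)\asymp f(k)$ uniformly
for $1\le k\le n/2$.

\begin{theorem}\label{subspace}
For $1\le k\le n/2$ and all $q$, the proportion of elements of $SL_n(q)$ that
fix a $k$-space lies between $i(n,k)$ and $Cf(k)$.
\end{theorem}

\begin{proof}
Proposition \ref{coupling} and its proof apply to $SL_n(q)$ for every $n\ge2$.
A union of cycles of total length $k$ gives a divisor of degree $k$. This proves
the lower bound.

Call a cycle of length $\ell$ \emph{split} if $t_\gamma$ lies in a field
$\F_{q^j}$ with $j$ a proper divisor of $\ell$. Given $w$ and all the other
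coordinates, $t_\gamma$ is uniform on a fiber of the norm map, which has at
least $q^{\ell-1}$ elements. So for $\ell\ge2$ the conditional chance that
$\gamma$ is split is at most $2q^{1-\ell/2}\le4\cdot2^{-\ell/2}$. Cycles of
length $1$ are never split. Let $a_D$ be the coefficient of $x^D$ in
$\exp(\sum_{\ell\ge2}4\cdot2^{-\ell/2}x^\ell/\ell)$. This function is analytic
for $|x|<\sqrt2$, so $a_D\le C(4/5)^D$.

Suppose that there is a divisor of degree $k$, and that the split cycles have
total length $D$. Then the other cycles have a subsum $k-j$ with $0\le j\le D$.
Take a union bound over the possible sets of split cycles, as in Lemma
\ref{weights}. The required proportion is at most
\[
\sum_{D\ge0}a_D\sum_{j=0}^{D}i(n-D,k-j).
\]
If $D\le k/2$, both $k-j$ and $n-D-(k-j)$ are at least $k/2$, so
$i(n-D,k-j)\le Cf(k)$. The terms with $D>k/2$ have a sum that is exponentially
small in $k$.
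\end{proof}

\section{Related results and applications}\label{related}

\subsection{The Chebotarev invariant}

Kowalski and Zywina \cite{KZ} define the Chebotarev invariant $c(G)$ as the
expected number of random elements that must be drawn before they invariably
generate $G$. Thus $c(G)=\sum_{m\ge0}(1-P_m(G))$. Splitting the elements into
blocks of four, Theorem \ref{four} gives $1-P_{4j}(G)\le(1-c)^j$ for simple $G$.
This recovers the theorem of \cite{ALT} that $c(G)$ is bounded on simple groups.

Theorem \ref{three} shows that $\liminf c(G)\ge4$ as the rank grows. Theorem
\ref{limit} and dominated convergence show that, for fixed $q$,
\[
\lim_{n\to\infty}c(PSL_n(q))=4+\sum_{m\ge4}\big(1-p_m(q)\big).
\]

\subsection{Polynomials over small fields}

Bary-Soroker and Kozma \cite{BK} use reduction modulo four primes to prove that
random integer polynomials are irreducible. They meet the same difficulty as we
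do: over a fixed field, the factors of small degree do not behave like the
cycles of a permutation. The shift $D$ in Proposition \ref{common} follows their
way around it. A shift of this kind controls large common degrees only. For
Theorem \ref{four} the small degrees must be excluded too, and this is the
purpose of conditioning on $R_K$.

\subsection{What is not proved}

The exponent $\beta$ is about $.0008$, so the constant $c$ given by our proof is
extremely small. We have no numerical estimate of $p_4(q)$. Theorem \ref{three}
comes without a rate. We have also not computed the limits for the unitary,
symplectic and orthogonal groups. There the types of the small invariant
subspaces depend on the unipotent part of an element as well as on its
characteristic polynomial.

\end{document}
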